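\documentclass{amsart}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=cyan]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ralg}{\mathbb{R}_{\mathrm{alg}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fe}{\mathfrak{e}}
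\newcommand{\fd}{\mathfrak{d}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\dep}{dep}

\title[Finite local complexity and arithmeticity]{Point Processes of Finite Local Complexity and the Arithmeticity of Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a real algebraic group contains a Delone set of finite local complexity if and only if its Lie algebra is defined over a number field. Each such group, unimodular or not, is a retract of a Lie group with a cocompact lattice, and hence carries a stationary point process whose realizations are such sets. Among all connected Lie groups, only countably many up to local isomorphism contain one. For simply connected nilpotent groups we obtain a dichotomy: either every free probability preserving action has a cocompact cross section with locally finite return times, or no action does. In each dimension, only finitely many of these groups contain a Delone set of a given complexity.
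\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The most ordered stationary point processes on a locally compact second countable (lcsc) group come from lattices. Avraham-Re'em, Bj\"orklund and Cullman~\cite{ABC1,ABC2} asked how much of this order can survive in a group that has no lattice. For a class of abelian groups containing \(\Q_p\), they showed that cut--and--project processes are the most periodic among the processes with uniformly discrete return times.

Many groups have no cut--and--project scheme either. One may still ask for \emph{finite local complexity}, a much weaker requirement. It is basic in Lagarias' theory of quasicrystals~\cite{Lag}, and it is assumed in much of the work on aperiodic order in nonabelian groups (see~\cite{BjHP,BeHP,EFR,Han}). This raises an existence problem:
\begin{quote}
\emph{Which groups carry a stationary point process with bounded gaps and with finitely many patterns of each size?}
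\end{quote}
One might expect that the points of a process can always be rounded off so as to leave finitely many patterns. We show that in Lie groups there is an arithmetic obstruction, and that for algebraic groups it is the only one.

\subsection{Return times and finite local complexity}

Let \(G\) be an lcsc group. A set \(P\subset G\) is {\bf relatively dense} if \(KP=G\) for some compact \(K\subset G\). It has {\bf finite local complexity} ({\bf FLC}) if \(PP^{-1}\) is locally finite, that is, meets each compact set in a finite set. A set with both properties is an {\bf FLC Delone set}.

For point processes we use the language of~\cite{ABC1,ABC2}. A {\bf cross section} of a Borel \(G\)-space \(X\) is a Borel set \(Y\subset X\) such that all the sets
\[Y_x\coloneqq\{g\in G:g.x\in Y\},\quad x\in X,\]
are nonempty and locally finite. An invariant probability measure on \(X\) turns \(x\mapsto Y_x\) into a stationary point process. We call \(Y\) {\bf cocompact} if \(K.Y=X\) for some compact \(K\subset G\), and {\bf FLC} if its return times set
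\[\Lambda_Y\coloneqq\{g\in G:g.Y\cap Y\neq\emptyset\}\]
is locally finite. The main results of~\cite{ABC2} make the stronger assumption that \(\Lambda_Y\) is uniformly discrete.

\subsection{The existence criterion for algebraic groups}

By a {\bf real algebraic group} we mean the identity component \(G=\mathbf{G}(\R)^{\circ}\) of the group of real points of a connected linear algebraic group \(\mathbf{G}\) over \(\R\). A real Lie algebra is {\bf defined over} a field \(k\subset\R\) if it has a basis with structure constants in \(k\).

\begin{mainthm}\label{mthm:alg}
Let \(G\) be a real algebraic group. The following are equivalent:
\begin{enumerate}
\item \(G\) contains an FLC Delone set.
\item Some ergodic probability preserving \(G\)-space has a cocompact FLC cross section.
\item Some semidirect product \(H\rtimes G\), with \(H\) a Lie group, has a cocompact lattice.
\item The Lie algebra of \(G\) is defined over a number field.
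\item The Lie algebra of the unipotent radical of \(G\) is defined over a number field.
\end{enumerate}
\end{mainthm}

The closest earlier results concern simply connected nilpotent groups. Such a group has a lattice exactly when its Lie algebra is defined over \(\Q\), by Malcev's theorem. It has an approximate lattice in the sense of~\cite{BjHa} exactly when its Lie algebra is defined over a number field, by Machado's theorem~\cite[Theorem~1.5]{Mac}. Machado's proof of necessity first places the approximate lattice inside a cut--and--project set. This is impossible for general FLC Delone sets, already in \(\R\).

Theorem~\ref{mthm:alg} needs neither an approximate group structure nor an invariant measure in (1). For instance, the groups \(G_\lambda\) with \(\lambda\) transcendental, singled out in~\cite[\S1.4]{ABC1} for having no cut--and--project action, contain no FLC Delone set at all. In the other direction, the theorem produces stationary FLC processes on groups that are not direct factors of any group with a lattice, such as the identity components of proper parabolic subgroups of semisimple groups.

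\begin{exm}\label{exm:nil}
For \(\lambda\in\R\setminus\{0,1\}\), let \(N_\lambda\) be the simply connected group whose Lie algebra \(\fn_\lambda\) has the basis \(x_1,y_1,\dotsc,x_4,y_4,z_1,z_2\) and the nonzero brackets
\[[x_1,y_1]=z_1,\quad[x_2,y_2]=z_2,\quad[x_3,y_3]=z_1+z_2,\quad[x_4,y_4]=z_1+\lambda z_2.\]
Let \(\mathfrak{z}\) be its center. The functionals \(f\in\mathfrak{z}^{\ast}\) for which \(f([\cdot,\cdot])\) is degenerate on \(\fn_\lambda/\mathfrak{z}\) form four lines, whose cross ratio in a suitable order is \(\lambda\). If \(\fn_\lambda\) is defined over a number field, these lines are the zeros of a binary form with algebraic coefficients. Thus \(N_\lambda\) contains an FLC Delone set if and only if \(\lambda\) is algebraic.
\end{exm}

The obstruction remains when patterns are compared by arbitrary isometries. An {\bf \(R\)-patch} of a subset \(\Delta\) of a Riemannian manifold is a pair \((\Delta\cap B(x,R),x)\), where \(x\in\Delta\) and \(B(x,R)\) is the closed ball.

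\begin{cor}\label{cor:riem}
Let \(N\) be a simply connected nilpotent Lie group with a left invariant Riemannian metric. Then \(N\) contains a Delone set that has, for every \(R\), finitely many \(R\)-patches up to isometries of \(N\), if and only if the Lie algebra of \(N\) is defined over a number field.
\end{cor}

\subsection{The obstruction for general Lie groups}

Let \(\mathbb{E}\) be the countable field of real exponentially algebraic numbers (see Section~\ref{sct:der}).

\begin{mainthm}\label{mthm:lie}
Let \(G\) be a connected Lie group with Lie algebra \(\fg\). If \(G\) contains an FLC Delone set, then \([\fg,\fg]\) is defined over a number field and \(\fg\) is defined over \(\mathbb{E}\). In particular, there are only countably many such groups up to local isomorphism.
\end{mainthm}

\begin{exm}
Let \(S_\theta=\R^2\rtimes\R\), where \(t\in\R\) acts by \(\operatorname{diag}(2^t,2^{\theta t})\) and \(\theta>1\). The Lie algebra determines \(\theta\), so for all but countably many \(\theta\) this three-dimensional group contains no FLC Delone set. For the transcendental value \(\theta=\log3/\log2\), however, \(P=\Z^2\times\Z\) is one. Indeed, \(P\) is relatively dense, and the slice of \(PP^{-1}\) at height \(n\in\Z\) lies in \(6^{-|n|}\Z^2\). So \(\mathbb{E}\) cannot be replaced by a number field in Theorem~\ref{mthm:lie}.
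\end{exm}

The obstruction arises as follows. A derivation \(\delta\) of the field \(\R\), applied to matrix entries, gives a homomorphism from \(G\) into an extension of \(G\) by a vector group. This homomorphism is in general discontinuous, but along an FLC set its increments over bounded distances take finitely many values. They can therefore be averaged. The result is a splitting of the Lie algebra extension, which shows that \(\delta\) does not deform \(\fg\).

The algebraic ingredients here are classical. Homomorphisms built from derivations appear in Borel--Tits~\cite{BT}, and descent to the constants of a derivation in Buium~\cite{Bui}. The comparison between the cohomology of a Lie group and that of the underlying discrete group was studied by Milnor~\cite{Mil} and, for nilpotent groups, by Haefliger~\cite{Hae}. Our averaging replaces the transfer from a cocompact lattice, and is akin to Shalom's use of amenability in large scale geometry~\cite{Sha}. The new point is that finite local complexity is enough to carry it out.

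\subsection{Cross sections for actions of nilpotent groups}

Rudolph~\cite{Rud} proved that the orbits of every free probability preserving \(\R^d\)-action can be measurably tiled by finitely many rectangles (see also~\cite{KQS}). For nilpotent groups, the corresponding problem for FLC cross sections has an all-or-nothing answer.

\begin{mainthm}\label{mthm:free}
Let \(G\) be a simply connected nilpotent Lie group with Lie algebra \(\fg\).
\begin{enumerate}
\item If \(\fg\) is defined over a number field, then every essentially free probability preserving \(G\)-space has, after removing an invariant null set, a cocompact FLC cross section.
\item Otherwise, no nonempty Borel \(G\)-space has a cocompact FLC cross section.
\end{enumerate}
\end{mainthm}

In case (1), the Poisson process has a factor whose realizations are FLC Delone sets, so such processes can be mixing. In contrast, uniformly discrete return times force a nontrivial Kronecker factor for non-discrete abelian groups~\cite[\S5.2]{ABC2}.

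\subsection{A finiteness theorem}

Let \(P\) be an FLC Delone set in a connected Lie group \(G\), and let \(O\) be a connected, open, relatively compact set with \(OP=G\). Two tiles \(Op\) and \(Op'\) overlap exactly when \(pp'^{-1}\) belongs to the finite set \(PP^{-1}\cap O^{-1}O\). Define the {\bf complexity} of \(G\) by
\[\cx(G)\coloneqq\inf\nolimits_{P,O}\left|PP^{-1}\cap O^{-1}O\right|\in\mathbb{N}\cup\{+\infty\}.\]

\begin{mainthm}\label{mthm:fin}
For all \(n,m\in\mathbb{N}\) there are, up to isomorphism, only finitely many simply connected nilpotent Lie groups \(G\) of dimension \(n\) with \(\cx(G)\leq m\).
\end{mainthm}

In Example~\ref{exm:nil}, therefore, \(\cx(N_\lambda)\) tends to infinity along every sequence of distinct algebraic numbers.

We do not have a necessary and sufficient condition outside the algebraic case, and we do not know how far Theorem~\ref{mthm:free} extends.

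\begin{que}
For which \(\theta\) does \(S_\theta\) contain an FLC Delone set? Does Theorem~\ref{mthm:free}(1) hold for all amenable real algebraic groups?
\end{que}

\section{FLC Delone sets and twisted cut--and--project spaces}

\subsection{Basic properties}

\begin{lem}\label{lem:basic}
Let \(G\) be an lcsc group.
\begin{enumerate}
\item If \(Y\) is a cocompact FLC cross section of a Borel \(G\)-space, then every \(Y_x\) is an FLC Delone set.
\item If \(G\) contains an FLC Delone set, then so does every covering group of \(G\), and so does every open subgroup of finite index.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), we have \(Y_xY_x^{-1}\subseteq\Lambda_Y\), and \(K.Y=X\) implies \(KY_x=G\). For (2), let \(P\) be an FLC Delone set with \(KP=G\). In a covering group take the preimage of \(P\). If \(G_o\) is open of finite index, pick a finite set \(F\) with \(F^{-1}G_o=G\) and put \(P_o\coloneqq FP\cap G_o\). Then \(P_oP_o^{-1}\subseteq FPP^{-1}F^{-1}\) is locally finite. Also \(P\subseteq F^{-1}P_o\), so that \((KF^{-1}\cap G_o)P_o=G_o\).
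\end{proof}

Abelian groups present no obstruction, even those of~\cite[\S2.2]{ABC2} that admit no abelian cut--and--project scheme.

\begin{exm}
Write an lcsc abelian group as \(\R^d\times G'\), where \(G'\) has a compact open subgroup \(G_0\). Let \(a_1,a_2,\dotsc\) generate \(G'\) modulo \(G_0\), and put \(G_n\coloneqq\langle G_0,a_1,\dotsc,a_n\rangle\) and \(d_n\coloneqq[G_n:G_{n-1}]\). Let \(P'\) consist of the finite sums \(\sum k_na_n\) with \(k_n\in\Z\), where \(0\leq k_n<d_n\) whenever \(d_n<\infty\). Then \(P'\) meets each coset of \(G_0\) once. The set \((P'-P')\cap G_n\) lies in finitely many cosets of \(\langle a_j:j\leq n,\ d_j=\infty\rangle\), and this subgroup is discrete because it meets \(G_0\) trivially. Hence \(\Z^d\times P'\) is an FLC Delone set.
\end{exm}

\subsection{Twisted cut--and--project spaces}

In a cut--and--project scheme, \(G\) commutes with the internal group \(H\). For finite local complexity it is enough that \(G\) normalizes \(H\).

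\begin{prop}\label{prop:twist}
Let \(L=H\rtimes G\) be an lcsc group with a cocompact lattice \(\Gamma\). For every sufficiently large compact set \(W\subset H\), the set \(Y_W\coloneqq\{w\Gamma:w\in W\}\) is a cocompact FLC cross section for the action of \(G\) on \(L/\Gamma\). Moreover, \(L/\Gamma\) carries an ergodic \(G\)-invariant probability measure.
\end{prop}

\begin{proof}
Let \(\pi:L\to G\) be the projection and let \(Q\subset L\) be compact with \(Q\Gamma=L\). If \(W\) contains \(\pi(\ell)^{-1}\ell\) for all \(\ell\in Q\), then \(\pi(Q).Y_W=L/\Gamma\). If \(g\in\Lambda_{Y_W}\), then \(w'^{-1}gw\in\Gamma\) for some \(w,w'\in W\), and \(\pi\) maps this element to \(g\). Thus, for compact \(C\subset G\),
\[\Lambda_{Y_W}\cap C\subseteq\pi\left(\Gamma\cap W^{-1}CW\right),\]
which is finite. Finally, the \(G\)-invariant probability measures on \(L/\Gamma\) form a compact convex set containing the \(L\)-invariant one, and any extreme point is ergodic.
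\end{proof}

For example, let \(G\) be the connected \(ax+b\) group. It is not unimodular, so no product \(G\times H\) has a lattice, whereas \(\mathrm{Sol}=\R\rtimes G\) has a cocompact one.

\section{Derivations and fields of definition}\label{sct:der}

A {\bf derivation} is an additive map \(\delta:\R\to\R\) with \(\delta(st)=\delta(s)t+s\delta(t)\). We extend it to \(\C\) by \(\delta(i)=0\), and apply it entrywise to vectors and matrices. The common kernel in \(\R\) of a set of derivations is its {\bf field of constants}. This field is algebraically closed in \(\R\), hence real closed. We need two cases.

The field of constants of all derivations is the field \(\Ralg\) of real algebraic numbers, since for transcendental \(t\) the derivation \(d/dt\) of \(\Q(t)\) extends to \(\R\).

Call \(\delta\) {\bf exponential} if \(\delta(e^z)=e^z\delta(z)\) for all \(z\in\C\), and let \(\mathbb{E}\) be the field of constants of the exponential derivations. By a theorem of Wilkie and Kirby~\cite[Theorem~1.1 and \S3]{Kir}, the complex numbers killed by all exponential derivations \(\partial:\C\to\C\) are the exponentially algebraic numbers, and these form a countable set. Given such a \(\partial\), put \(\partial'(z)\coloneqq\overline{\partial(\bar z)}\). Then \((\partial+\partial')/2\) and \((\partial-\partial')/2i\) are exponential and preserve \(\R\). So \(\mathbb{E}\) is the set of real exponentially algebraic numbers, and it is countable.

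\subsection{Descent to the constants}

\begin{defn}
A {\bf \(\delta\)-connection} on a finite dimensional real vector space is an additive self-map \(D\) with \(D(tx)=\delta(t)x+tDx\) for all scalars \(t\) and vectors \(x\). A {\bf \(\delta\)-derivation} of a real Lie algebra is a \(\delta\)-connection with \(D[x,y]=[Dx,y]+[x,Dy]\).
\end{defn}

On \(\R^n\) the \(\delta\)-connections are the maps \(\delta+A\) with \(A\in\gl_n(\R)\). For a Lie bracket \(c\) on \(\R^n\) put
\[(A\cdot c)(x,y)\coloneqq Ac(x,y)-c(Ax,y)-c(x,Ay).\]
This is the derivative of the action of \(\GL_n(\R)\) on brackets. Evaluating on basis vectors shows that
\begin{equation}\label{eq:conn}
\delta+A\text{ is a }\delta\text{-derivation of }(\R^n,c)\iff\delta c+A\cdot c=0.
\end{equation}
In particular, a Lie algebra defined over the constants of \(\delta\) has a \(\delta\)-derivation. The next lemma, with \(N=r=0\), gives a converse.

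\begin{lem}\label{lem:descent}
Let \(\mathcal{D}\) be a set of derivations with field of constants \(k\). Let \(\fu\) be a real Lie algebra, and let \(x_1,\dotsc,x_r\in\gl(\fu)\oplus\gl_N(\R)\). Suppose that for each \(\delta\in\mathcal{D}\) there are a \(\delta\)-derivation of \(\fu\) and a \(\delta\)-connection on \(\R^N\) whose direct sum commutes with every \(x_j\). Then \(\fu\) and \(\R^N\) have bases in which the structure constants of \(\fu\) and the entries of all \(x_j\) lie in \(k\).
\end{lem}

\begin{proof}
Identify \(\fu\) with \((\R^n,c)\), and regard \(\xi\coloneqq(c,x_1,\dotsc,x_r)\) as a vector in a representation of \(\mathbf{C}\coloneqq\GL_n\times\GL_N\) defined over \(\Q\). We must find a point with coordinates in \(k\) in the orbit \(\mathcal{O}\coloneqq\mathbf{C}(\R)\xi\). A connection \(\delta+A\) commutes with \(x_j\) exactly when \(\delta x_j+[A,x_j]=0\). Together with \eqref{eq:conn}, the hypothesis thus says that \(\delta\xi\) is tangent to \(\mathcal{O}\) at \(\xi\) for every \(\delta\in\mathcal{D}\).

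Let \(I\) be the ideal of real polynomials vanishing on \(\mathcal{O}\). Write \(f^\delta\) for the result of applying \(\delta\) to the coefficients of \(f\). For \(f\in I\), \(\delta\in\mathcal{D}\) and \(a\in\mathbf{C}(\Q)\),
\[0=\delta\left(f(a\xi)\right)=f^\delta(a\xi)+df_{a\xi}(a\,\delta\xi)=f^\delta(a\xi),\]
because \(a\,\delta\xi\) is tangent to \(\mathcal{O}\) at \(a\xi\). As \(\mathbf{C}(\Q)\xi\) is dense in \(\mathcal{O}\), we get \(f^\delta\in I\). Consider the elements of \(I\) up to a given degree, and take their basis in reduced echelon form with respect to the monomials. For \(f\) in this basis, all pivot coefficients of \(f^\delta\) vanish, so \(f^\delta=0\). Hence \(I\) is spanned by polynomials over \(k\).

Let \(Z\) be the complex zero set of \(I\), which is the Zariski closure of \(\mathbf{C}(\C)\xi\). This complex orbit is smooth and Zariski open in \(Z\), and the orbit map from \(\mathbf{C}(\R)\) to its real points is a submersion. So \(\mathcal{O}\) is open in \(Z(\R)\), and there is an open box \(B\ni\xi\) with rational vertices such that \(B\cap Z(\R)\subseteq\mathcal{O}\). This nonempty semialgebraic set is defined over the real closed field \(k\). By the Tarski--Seidenberg principle it has a point with coordinates in \(k\).
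\end{proof}

\subsection{The chain rule for the matrix exponential}

For a derivation \(\delta\) put
\[\eta(z)\coloneqq e^{-z}\delta(e^z)-\delta(z),\quad z\in\C.\]
The function \(\eta\) is additive, and it vanishes if \(\delta\) is exponential. For a square matrix \(x\), let \(\eta(x)\) be the matrix that acts as the scalar \(\eta(\lambda)\) on the generalized \(\lambda\)-eigenspace of \(x\), for each eigenvalue \(\lambda\).

\begin{lem}\label{lem:chain}
For every \(x\in\gl_N(\R)\),
\begin{equation}\label{eq:chain}
\delta(e^x)e^{-x}-\int_0^1e^{tx}(\delta x)e^{-tx}\,dt=\eta(x).
\end{equation}
If \(x\) lies in the Lie algebra \(\fa\) of an algebraic subgroup of \(\GL_N(\R)\), then \(\eta(x)\in\fa\).
\end{lem}

\begin{proof}
Denote the left hand side by \(\Phi(x)\), allowing complex \(x\). For \(h\in\GL_N(\C)\) and \(a\coloneqq h^{-1}\delta h\), every matrix \(y\) satisfies \(\delta(hyh^{-1})=h(\delta y+[a,y])h^{-1}\). Since
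\[[a,e^x]e^{-x}=a-e^xae^{-x}=\int_0^1e^{tx}[a,x]e^{-tx}\,dt,\]
it follows that \(\Phi(hxh^{-1})=h\Phi(x)h^{-1}\). It therefore suffices to treat a Jordan block \(x=\lambda+J\). Here \(J\) and \(e^J\) have rational entries, so \(\delta x=\delta(\lambda)\) and \(\delta(e^x)=\delta(e^\lambda)e^J\). This gives \eqref{eq:chain}, which also shows that \(\eta(x)\) is real when \(x\) is.

If \(x\in\fa\), then \(\fa\) contains the semisimple part of \(x\), which we write as \(\operatorname{diag}(\lambda_j)\) in a complex basis. By~\cite[\S7.3]{BorLAG}, \(\fa\otimes\C\) contains every \(\operatorname{diag}(\mu_j)\) such that the \(\mu_j\) satisfy all integer linear relations satisfied by the \(\lambda_j\). Since \(\eta\) is additive, this applies to \(\mu_j=\eta(\lambda_j)\).
\end{proof}

\section{The main obstruction}

\subsection{Averaging along a relatively dense set}

A {\bf vector extension} of a Lie group \(G\) is an exact sequence of Lie groups
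\[1\longrightarrow V\longrightarrow E\xrightarrow{\ q\ }G\longrightarrow1,\]
where \(V\) is a finite dimensional real vector space. Conjugation gives a linear action of \(G\) on \(V\). A {\bf controlled lift} of \(P\subset G\) is a map \(\sigma:P\to E\) with \(q\circ\sigma=\mathrm{id}_P\) such that
\[\left\{\sigma(p)\sigma(p')^{-1}:p,p'\in P,\ pp'^{-1}\in C\right\}\]
is relatively compact for every compact \(C\subset G\).

\begin{prop}\label{prop:average}
Let \(E\) be a vector extension of a connected Lie group \(G\). If some relatively dense set \(P\subset G\) has a controlled lift, then the map of Lie algebras \(\fe\to\fg\) has a section that is a Lie algebra homomorphism.
\end{prop}

\begin{proof}
Let \(\sigma\) be the lift. Pick compact sets \(K\subset G\) and \(\widetilde K\subset E\) with \(KP=G\) and \(q(\widetilde K)\supseteq K\). For each \(g\in G\) choose a decomposition \(g=k_gp_g\) with \(k_g\in K\) and \(p_g\in P\), and choose \(\tilde k_g\in\widetilde K\) above \(k_g\). Put \(F(g)\coloneqq\tilde k_g\sigma(p_g)\). Since \(V\) is contractible, there is a continuous map \(s:G\to E\) with \(q\circ s=\mathrm{id}_G\). Define \(v:G\times G\to V\) by
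\[F(hg)F(g)^{-1}=v(h,g)\,s(h).\]
If \(h\) lies in a compact set \(C\), then \(p_{hg}p_g^{-1}\in K^{-1}CK\). Hence \(v\) is bounded on \(C\times G\). Writing \(V\) additively and putting \(\omega(h',h)\coloneqq s(h')s(h)s(h'h)^{-1}\in V\), we have
\begin{equation}\label{eq:cocyc}
v(h'h,g)=v(h',hg)+h'\cdot v(h,g)+\omega(h',h).
\end{equation}

Let \(R\) be the solvable radical of \(G\), with Lie algebra \(\fr\). It is amenable as a discrete group, so there is a left invariant mean on all bounded functions on \(R\). For \(h\in R\), let \(\bar v(h)\in V\) be the mean of \(g\mapsto v(h,g)\) over \(R\), taken coordinatewise. Averaging \eqref{eq:cocyc} shows that
\[\theta:R\longrightarrow E,\quad\theta(h)\coloneqq\bar v(h)\,s(h),\]
is a homomorphism. It satisfies \(q\circ\theta=\mathrm{id}_R\), and it maps compact sets to relatively compact sets. The limits of the convergent sequences \(\theta(h_n)\) with \(h_n\to e\) form a bounded subgroup of \(V\), which must be trivial. Therefore \(\theta\) is continuous, hence smooth, and its derivative splits \(\fe\to\fg\) over \(\fr\).

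Thus the class of \(\fe\) lies in the kernel of the restriction map \(H^2(\fg,V)\to H^2(\fr,V)\). By the Hochschild--Serre spectral sequence~\cite{HS}, this kernel has a filtration whose two graded pieces are subquotients of \(H^2(\fg/\fr,V^{\fr})\) and \(H^1(\fg/\fr,H^1(\fr,V))\). Both groups vanish by Whitehead's lemmas, since \(\fg/\fr\) is semisimple. So the class of \(\fe\) is zero.
\end{proof}

\subsection{From finite local complexity to derivations}

\begin{thm}\label{thm:obstr}
Let \(G\) be a connected Lie group containing an FLC Delone set, and let \(\delta\) be a derivation. Suppose that \(\fg\subseteq\fa\subseteq\gl_N(\R)\) are Lie subalgebras, where \(\fg\) is the Lie algebra of \(G\), and that \(\eta(x)\in\fa\) for all \(x\in\fg\). Then there is an additive map \(D:\fg\to\fa\) with
\[D(tx)=\delta(t)x+tDx\quad\text{and}\quad D[x,y]=[Dx,y]+[x,Dy]\qquad(t\in\R,\ x,y\in\fg).\]
\end{thm}

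\begin{proof}
By Lemma~\ref{lem:basic}(2) we may assume that \(G\) is simply connected. The inclusion of \(\fg\) then integrates to \(\rho:G\to\GL_N(\R)\), and \(G\) acts by conjugation on the vector spaces \(\gl_N(\R)\), \(\fa\) and \(Q\coloneqq\gl_N(\R)/\fa\).

Define \(\kappa:\fg\to Q\) by \(\kappa(x)\coloneqq\delta x+\fa\). This map is \(\R\)-linear, since \(\delta(tx)-t\,\delta x=\delta(t)x\in\fa\). By the Leibniz rule, \(x\mapsto(\kappa(x),x)\) is a Lie algebra homomorphism \(\fg\to Q\rtimes\fg\). It integrates to a smooth homomorphism \(g\mapsto(\beta(g),g)\) from \(G\) to \(Q\rtimes G\), and
\[\beta(\exp x)=\int_0^1e^{tx}(\delta x)e^{-tx}\,dt+\fa,\quad x\in\fg.\]
Regarding \(\gl_N(\R)\) as a vector group, put
\[E\coloneqq\left\{(v,g)\in\gl_N(\R)\rtimes G:v+\fa=\beta(g)\right\}.\]
This is a vector extension of \(G\) with kernel \(\fa\). Its Lie algebra consists of the pairs \((v,x)\) with \(\delta x-v\in\fa\).

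Next let \(b(g)\coloneqq\delta(\rho(g))\rho(g)^{-1}\). By the Leibniz rule, \(\sigma(g)\coloneqq(b(g),g)\) is a homomorphism of abstract groups \(G\to\gl_N(\R)\rtimes G\). By \eqref{eq:chain} and the hypothesis on \(\eta\), we have \(\sigma(\exp x)\in E\) for all \(x\in\fg\). The exponentials generate \(G\), so \(\sigma(G)\subseteq E\).

Let \(P\subset G\) be an FLC Delone set. If \(p,p'\in P\) and \(pp'^{-1}\) lies in a compact set \(C\), then \(\sigma(p)\sigma(p')^{-1}\) lies in the finite set \(\sigma(PP^{-1}\cap C)\). Thus \(\sigma|_P\) is a controlled lift. Proposition~\ref{prop:average} now gives a linear map \(\lambda:\fg\to\gl_N(\R)\) with \(\delta x-\lambda x\in\fa\) and \(\lambda[x,y]=[\lambda x,y]+[x,\lambda y]\). Take \(D\coloneqq\delta-\lambda\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:lie}]
By Ado's theorem we may assume \(\fg\subseteq\gl_N(\R)\). Let \(\fa\) be the Lie algebra of the smallest algebraic subgroup whose Lie algebra contains \(\fg\). Then \([\fa,\fa]=[\fg,\fg]\) by~\cite[Corollary~7.9]{BorLAG}. By Lemma~\ref{lem:chain}, Theorem~\ref{thm:obstr} applies to every derivation \(\delta\). The resulting map \(D\) sends \([\fg,\fg]\) into \([\fa,\fa]\), so it restricts to a \(\delta\)-derivation of \([\fg,\fg]\). By Lemma~\ref{lem:descent}, \([\fg,\fg]\) is defined over \(\Ralg\), and hence over a number field.

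If \(\delta\) is exponential then \(\eta=0\), and Theorem~\ref{thm:obstr} applies with \(\fa=\fg\). By Lemma~\ref{lem:descent}, \(\fg\) is defined over \(\mathbb{E}\).
\end{proof}

\section{The existence criterion}

\subsection{Proof of Theorem~\ref{mthm:alg}}

Let \(G=\mathbf{G}(\R)^\circ\). Fix a Levi decomposition \(\mathbf{G}=\mathbf{U}\rtimes\mathbf{M}\) over \(\R\), with \(\mathbf{U}\) the unipotent radical and \(\mathbf{M}\) connected reductive, and write \(\fg=\fu\rtimes\fm\) accordingly.

The implication (3)\(\Rightarrow\)(2) is Proposition~\ref{prop:twist}, and (2)\(\Rightarrow\)(1) is Lemma~\ref{lem:basic}(1). For (1)\(\Rightarrow\)(4), embed \(\mathbf{G}\) in some \(\GL_N\). By Lemma~\ref{lem:chain}, Theorem~\ref{thm:obstr} applies with \(\fa=\fg\) to every derivation, and Lemma~\ref{lem:descent} gives (4).

For (4)\(\Rightarrow\)(5), let \(\fn\) be the largest nilpotent ideal of \(\fg\). Its formation commutes with extension of scalars in characteristic zero, so \(\fn\) is defined over \(\Ralg\) and has a \(\delta\)-derivation \(D\) for every \(\delta\). We have \(\fn=\fu\oplus(\fn\cap\fm)\). The nilpotent ideal \(\fn\cap\fm\) of \(\fm\) is central in \(\fm\), so its elements act on \(\fg\) both semisimply and nilpotently, that is, trivially. Hence the projection \(\fn\to\fu\) is a homomorphism, and its composition with \(D|_{\fu}\) is a \(\delta\)-derivation of \(\fu\). Lemma~\ref{lem:descent} gives (5).

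It remains to prove (5)\(\Rightarrow\)(3). We first descend \(\mathbf{G}\) to a number field. We then enlarge it to a \(\Q\)-group with anisotropic reductive part, adapting Borel's construction of cocompact lattices in semisimple groups~\cite{Bor63}.

\subsubsection*{\textbf{Step~1}}
We show that \(\mathbf{U}\), \(\mathbf{M}\) and the action of \(\mathbf{M}\) on \(\mathbf{U}\) can be defined over \(\Ralg\).

\smallskip

Using a faithful representation of \(\mathbf{M}\), regard it as a subgroup of \(\GL(\fu)\times\GL_N\). The semisimple algebra \([\fm,\fm]\) is defined over \(\Ralg\). Indeed, if \(c\) is its bracket in some basis, then applying \(\delta\) to the Jacobi identity shows that \(\delta c\) is a \(2\)-cocycle. By Whitehead's lemma it has the form \(-A\cdot c\), so \eqref{eq:conn} and Lemma~\ref{lem:descent} apply. The connected center of \(\mathbf{M}\) is an almost direct product of one-dimensional real tori. Hence the center of \(\fm\) has a basis of semisimple matrices with eigenvalues in \(\Z\cup i\Z\). Joining the two bases gives a basis \(x_1,\dotsc,x_r\) of \(\fm\) with structure constants in \(\Ralg\).

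Fix a derivation \(\delta\). By (5), \(\fu\) has a \(\delta\)-derivation. Let \(D\) be its direct sum with any \(\delta\)-connection on \(\R^N\). Each commutator \([D,x_j]\) is \(\R\)-linear and belongs to \(\fd\coloneqq\operatorname{Der}(\fu)\oplus\gl_N(\R)\). Let \(z:\fm\to\fd\) be the linear map with \(z(x_j)=[D,x_j]\). Since \(\delta\) kills the structure constants of \(\fm\), the map \(z\) is a \(1\)-cocycle for the adjoint action of \(\fm\) on \(\fd\).

As \(\mathbf{M}\) is reductive, \(\fd=\fd^{\fm}\oplus\fd'\), where \(\fd'\) is a semisimple \(\fm\)-module without nonzero invariants. For such a module \(H^1(\fm,\fd')=0\) by~\cite[Theorem~10]{HS}. Adding to \(D\) a suitable element of \(\fd\), we may therefore assume that \(z\) takes values in \(\fd^{\fm}\). The cocycle identity then shows that \(z\) vanishes on \([\fm,\fm]\). For a central basis element \(x_j\), the minimal polynomial \(f\) has rational coefficients and simple roots. Since \(z(x_j)\) commutes with \(x_j\),
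\[0=[D,f(x_j)]=f'(x_j)\,z(x_j),\]
and \(f'(x_j)\) is invertible. So \(z=0\), that is, \(D\) commutes with every \(x_j\).

By Lemma~\ref{lem:descent}, in suitable bases the bracket of \(\fu\) and all the \(x_j\) have coefficients in \(\Ralg\). Then \(\mathbf{U}\), identified with \(\fu\) through the Baker--Campbell--Hausdorff formula, is defined over \(\Ralg\). A connected algebraic subgroup is determined by its Lie algebra, so \(\mathbf{M}\subseteq\GL(\fu)\times\GL_N\) is stable under \(\operatorname{Aut}(\C/\Ralg)\). Thus \(\mathbf{M}\), together with its action on \(\fu\), is defined over \(\Ralg\).

\subsubsection*{\textbf{Step~2}}
We arrange that \(\mathbf{M}\) is stable under transposition.

\smallskip

View \(\mathbf{M}\) inside \(\GL_n\), where \(n=\dim\fu+N\). By Mostow's theorem~\cite{Mos}, a real reductive algebraic group is self-adjoint for some inner product. So there is a positive definite symmetric matrix \(B\) with \(B^{-1}\,{}^t\fm\,B=\fm\). This is a semialgebraic condition on \(B\) over \(\Ralg\), so we may take \(B\), and then also \(B^{1/2}\), with entries in \(\Ralg\). After conjugating the embedding by \(B^{1/2}\), the group \(\mathbf{M}\) is stable under transposition. From now on \(\mathbf{G}=\mathbf{U}\rtimes\mathbf{M}\) and this embedding are defined over a number field \(k\subset\R\).

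\subsubsection*{\textbf{Step~3}}
We construct the lattice.

\smallskip

Pick a prime \(p\) that is unramified in \(k\), so that \(t^4-p\) is irreducible over \(k\) by Eisenstein's criterion. Put \(F\coloneqq k(p^{1/2})\) and \(F'\coloneqq k(p^{1/4})\), and let \(\varsigma\) be the nontrivial automorphism of \(F'/F\). Define an \(F\)-subgroup \(\mathbf{M}^\dagger\) of the Weil restriction \(\Res_{F'/F}\mathbf{M}\) by
\[\mathbf{M}^\dagger(A)\coloneqq\left\{m\in\mathbf{M}(F'\otimes_FA):{}^t\varsigma(m)\,m=1\right\}\quad\text{for every }F\text{-algebra }A,\]
and put
\[\mathbf{G}^\dagger\coloneqq\left(\Res_{F'/F}\mathbf{U}\right)\rtimes\mathbf{M}^\dagger\subseteq\Res_{F'/F}\mathbf{G}.\]
Let \(v_+\) and \(v_-\) be the real places of \(F\) that extend the inclusion of \(k\) and send \(p^{1/2}\) to \(\sqrt p\) and \(-\sqrt p\) respectively. At \(v_+\) we have \(F'\otimes_F\R=\R\times\R\), and \(\varsigma\) exchanges the factors. Therefore
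\begin{equation}\label{eq:split}
\mathbf{G}^\dagger(F_{v_+})=\left\{(um,u'\,{}^tm^{-1}):u,u'\in\mathbf{U}(\R),\ m\in\mathbf{M}(\R)\right\}\subseteq\mathbf{G}(\R)\times\mathbf{G}(\R).
\end{equation}
The same computation shows that \(\mathbf{M}^\dagger\) is isomorphic to \(\mathbf{M}\) over \(F_{v_+}\), so it is connected and reductive. At \(v_-\) we have \(F'\otimes_F\R=\C\), and \(\varsigma\) is complex conjugation. So \(\mathbf{M}^\dagger(F_{v_-})=\mathbf{M}(\C)\cap\mathrm{U}(n)\) is compact, and \(\mathbf{M}^\dagger\) contains no nontrivial \(F\)-split torus.

Thus \(\mathbf{L}\coloneqq\Res_{F/\Q}\mathbf{G}^\dagger\) is a connected \(\Q\)-group whose reductive part is anisotropic over \(\Q\). For such a group \(\mathbf{L}(\R)/\mathbf{L}(\Z)\) is compact, by the theorem of Borel--Harish-Chandra and Mostow--Tamagawa~\cite[Theorem~4.12]{PR}. Hence
\[L\coloneqq\mathbf{L}(\R)^\circ=\prod\nolimits_{v\mid\infty}\mathbf{G}^\dagger(F_v)^\circ\]
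has a cocompact lattice. Let \(\pi:L\to G\) be the projection to the factor at \(v_+\), followed by the first coordinate in \eqref{eq:split}. The homomorphism \(um\mapsto(um,{}^tm^{-1})\) from \(G\) into that factor is a section of \(\pi\). So \(L\cong(\ker\pi)\rtimes G\), which proves (3).\qed

\subsection{Proof of Corollary~\ref{cor:riem}}

If the Lie algebra \(\fn\) of \(N\) is defined over a number field, Theorem~\ref{mthm:alg} gives an FLC Delone set \(P\). Then \(P^{-1}\) is a Delone set with finitely many \(R\)-patches up to left translations.

Conversely, let \(\Delta\) be a set as in the statement, and let every point of \(N\) be within distance \(r\) of \(\Delta\). The isometry group of \(N\) is \(I=N\rtimes C\), where \(C\) is the compact group of isometric automorphisms~\cite{Wil}. So \(I^\circ\) is a real algebraic group with unipotent radical \(N\). By Theorem~\ref{mthm:alg} and Lemma~\ref{lem:basic}(2), it suffices to find an FLC Delone set in \(I\).

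Write \(B_R\coloneqq B(e,R)\), and let \(A_1,\dotsc,A_m\subset B_{3r}\) represent the \(3r\)-patches of \(\Delta\), each centered at \(e\). For every unit vector \(x\) orthogonal to \([\fn,\fn]\), the set \(A_j\) has a point within distance \(r\) of \(\exp(2rx)\). The projection to the Euclidean space \(N/[N,N]\) is \(1\)-Lipschitz, so the image of this point is not orthogonal to \(x\). Hence \(\log A_j\) spans \(\fn\) modulo \([\fn,\fn]\), and therefore generates \(\fn\). As \(e\in A_j\), an isometry is determined by its restriction to \(A_j\). In particular, the stabilizer of the finite set \(A_j\) in \(C\) is finite.

Put
\[P\coloneqq\left\{g\in I:g\Delta\cap B_{3r}\in\{A_1,\dotsc,A_m\}\right\}.\]
Given \(g\in I\), pick \(y\in\Delta\) with \(gy\in B_r\), and \(p\in P\) with \(py=e\). Then \(gp^{-1}\) moves \(e\) by at most \(r\), so \(P\) is relatively dense. Now fix \(R>0\). The sets \(p\Delta\cap B_{R+3r}\), \(p\in P\), lie in finitely many \(C\)-orbits. Two of them that lie in the same orbit and meet \(B_{3r}\) in the same \(A_j\) differ by an element of the stabilizer of \(A_j\). So there are finitely many such sets. If \(p,p'\in P\) and \(pp'^{-1}\) moves \(e\) by at most \(R\), then \(pp'^{-1}\) maps some \(A_j\) into one of these finite sets. This leaves finitely many possibilities for \(pp'^{-1}\), so \(P\) has FLC.\qed

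\section{Cross sections for free actions of nilpotent groups}

Part (2) of Theorem~\ref{mthm:free} follows from Theorem~\ref{mthm:alg} and Lemma~\ref{lem:basic}(1). For part (1) we map the given space to a cut--and--project space. In general no such map is equivariant, so we allow it to drift at bounded speed in the internal directions. This is enough for finite local complexity.

Let \(G\) be a simply connected nilpotent Lie group and \((X,\mu)\) an essentially free probability preserving \(G\)-space. We use the following facts from~\cite[Theorem~4.2 and Proposition~4.3]{KPV}. After removing an invariant null set, the action is free and has a cocompact cross section \(Y_o\). The orbit relation \(\cR\) on \(Y_o\) is a countable Borel equivalence relation, and it preserves the normalized transverse measure \(\nu\). An \(\cR\)-invariant \(\nu\)-conull set has \(\mu\)-conull \(G\)-saturation. Finally, \(\cR\) is amenable because \(G\) is. By~\cite{CFW}, off an invariant null set \(\cR\) is then an increasing union of finite Borel equivalence relations. Invariant null sets will be discarded without further mention.

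Define \(\omega:\cR\to G\) by \(\omega(y',y).y=y'\). Let \(d(y',y)\) be the distance from \(\omega(y',y)\) to \(e\) in a right invariant Riemannian metric. On each \(\cR\)-class, \(d\) is a metric with finite balls.

\subsection{A lemma on cocycles}

For a function \(\phi\) from \(Y_o\) to an abelian group, write \(\nabla\phi(y',y)\coloneqq\phi(y')-\phi(y)\).

\begin{lem}\label{lem:lip}
Let \(T\) be a torus, \(\alpha:\R\to T\) a continuous homomorphism with dense image, and \(\tau:\cR\to T\) a Borel cocycle. Then there are a Borel cocycle \(h:\cR\to\R\) and a Borel map \(\phi:Y_o\to T\) such that
\[|h|\leq d\quad\text{and}\quad\tau+\alpha\circ h=\nabla\phi.\]
\end{lem}

\begin{proof}
Let \(\|\cdot\|\) be the distance to \(0\) in an invariant metric on \(T\). For \(n\geq1\) choose \(r_n\) such that \(\alpha\) maps some finite subset of \([0,r_n]\) onto a \(2^{-n}\)-dense set. Write \(\cR=\bigcup_n\cR_n\) with \(\cR_n\) finite and increasing. Let \(\dep_n(y)\) be the distance from \(y\) to the complement of its \(\cR_n\)-class in its \(\cR\)-class. Balls are finite, so \(\dep_n\to\infty\) pointwise. Passing to a subsequence of \((\cR_n)\), we may assume that
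\begin{equation}\label{eq:depth}
\nu\left(\dep_n<2^nr_n\right)\leq2^{-n}.
\end{equation}

Using a Borel choice of a point in each \(\cR_n\)-class, we find a Borel map \(\psi_n:Y_o\to T\) with \(\tau=\nabla\psi_n\) on \(\cR_n\). Then \(\psi_{n+1}-\psi_n\) is constant on \(\cR_n\)-classes. So there is a Borel function \(w_n:Y_o\to[0,r_n]\), constant on \(\cR_n\)-classes, with \(\|\psi_{n+1}-\psi_n+\alpha\circ w_n\|\leq2^{-n}\). Put
\[u_n\coloneqq\min\left\{w_n,2^{-n}\dep_n\right\}.\]
We claim that \(|\nabla u_n|\leq2^{-n}d\). Within an \(\cR_n\)-class this holds because \(w_n\) is constant and \(\dep_n\) is \(1\)-Lipschitz. If \(y\) and \(y'\) lie in different \(\cR_n\)-classes, then both \(u_n(y)\) and \(u_n(y')\) lie in \([0,2^{-n}d(y',y)]\). Hence \(h\coloneqq\sum_{n\geq1}\nabla u_n\) is a cocycle with \(|h|\leq d\).

Let \(\phi_n\coloneqq\psi_n+\alpha\circ(u_1+\dotsb+u_{n-1})\). By \eqref{eq:depth} and the Borel--Cantelli lemma, at almost every point \(u_n=w_n\) for all large \(n\), and then \(\|\phi_{n+1}-\phi_n\|\leq2^{-n}\). So \(\phi_n\) converges almost everywhere to some \(\phi\), and \(\nabla\phi=\lim_n\nabla\phi_n=\tau+\alpha\circ h\).
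\end{proof}

\subsection{Proof of Theorem~\ref{mthm:free}(1)}

Let \(G\) have nilpotency class \(s\), and write \(\fg=\fg_k\otimes_k\R\) for a number field \(k\subset\R\). Enlarging \(k\), we may assume that it has distinct archimedean places \(v_0,v_1,\dotsc,v_s\), where \(v_0\) is the given inclusion.

\subsubsection*{\textbf{Step~1}}
We set up a tower of torus bundles, and one direction of drift for each level.

\smallskip

Let \(L\) be the simply connected group with Lie algebra \(\fg_k\otimes_\Q\R=\bigoplus_{v\mid\infty}\fg_k\otimes_kk_v\). Identify \(G\) with its direct factor at \(v_0\), and let \(\pi:L\to G\) be the projection. By Malcev's theory~\cite[Ch.~II]{Rag}, there is a cocompact lattice \(\Gamma<L\) whose logarithms span \(\fg_k\) over \(\Q\), and it meets each term of the lower central series \(L=L^1\supseteq\dotsb\supseteq L^{s+1}=\{e\}\) in a lattice. Put
\[\Xi_j\coloneqq L/L^{j+1}\Gamma\quad(0\leq j\leq s),\qquad T_j\coloneqq L^j/L^{j+1}(\Gamma\cap L^j)\quad(1\leq j\leq s).\]
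Left multiplication by \(L^j\) induces a free action of the torus \(T_j\) on \(\Xi_j\). This action commutes with that of \(L\), and its orbits are the fibers of \(\Xi_j\to\Xi_{j-1}\).

Let \(N_j\coloneqq\fg_k^j/\fg_k^{j+1}\). Then \(T_j\) is the quotient of \(N_j\otimes_\Q\R\) by a lattice contained in \(N_j\). A nontrivial character of \(T_j\) is given by a nonzero \(\Q\)-linear form on \(N_j\). Such a form equals \(\operatorname{Tr}_{k/\Q}\circ f\) for a nonzero \(k\)-linear form \(f\), so its real extension restricts to the nonzero form \(\operatorname{Tr}_{k_v/\R}\circ f\) on each summand \(N_j\otimes_kk_v\). Avoiding countably many hyperplanes, we can choose \(z_j\in\fg_k^j\otimes_kk_{v_j}\) such that \(t\mapsto\exp(tz_j)\) induces a homomorphism \(\alpha_j:\R\to T_j\) with dense image. Since the places are distinct, \(z_1,\dotsc,z_s\) commute with each other and with \(\fg\).

\subsubsection*{\textbf{Step~2}}
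We construct Borel cocycles \(h_j:\cR\to\R\) with \(|h_j|\leq d\), and Borel maps \(\Phi_j:Y_o\to\Xi_j\), such that
\begin{equation}\label{eq:equiv}
\Phi_j(y')=c_j(y',y)\Phi_j(y)\text{ on }\cR,\quad\text{where }c_j\coloneqq\omega\cdot\exp(h_1z_1+\dotsb+h_jz_j).
\end{equation}

\smallskip

By the commutation noted in Step~1, each \(c_j\) will be a cocycle into \(L\). For \(j=0\) the space \(\Xi_0\) is a point. Given \(\Phi_{j-1}\), lift it to a Borel map \(\Psi:Y_o\to\Xi_j\). There is a unique \(\tau:\cR\to T_j\) with
\[c_{j-1}(y',y)\Psi(y)=\tau(y',y).\Psi(y'),\]
and \(\tau\) is a Borel cocycle because the actions of \(T_j\) and \(L\) commute. Apply Lemma~\ref{lem:lip} to \(\tau\) and \(\alpha_j\) to obtain \(h_j\) and \(\phi\), and put \(\Phi_j(y)\coloneqq\phi(y).\Psi(y)\). Then
\[c_j(y',y)\Phi_j(y)=\big(\phi(y)+\alpha_j(h_j(y',y))+\tau(y',y)\big).\Psi(y')=\phi(y').\Psi(y')=\Phi_j(y').\]

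\subsubsection*{\textbf{Step~3}}
We use \(\Phi_s\) to move the points of \(Y_o\).

\smallskip

Since \(\Xi_s=L/\Gamma\) is compact, there are a compact set \(Q\subset L\) and a Borel map \(\ell:Y_o\to Q\) with \(\Phi_s(y)=\ell(y)\Gamma\). By \eqref{eq:equiv},
\[\gamma(y',y)\coloneqq\ell(y')^{-1}c_s(y',y)\ell(y)\in\Gamma.\]
Define
\[Y\coloneqq\left\{\pi(\ell(y))^{-1}.y:y\in Y_o\right\}.\]
This set is Borel, being the image of a countable-to-one Borel map. It is cocompact, since \(Y_o\subseteq\pi(Q).Y\). As the action is free, every \(g\in\Lambda_Y\) has the form
\[g=\pi(\ell(y'))^{-1}\,\omega(y',y)\,\pi(\ell(y))=\pi\left(\gamma(y',y)\right)\quad\text{for some }(y',y)\in\cR.\]
If \(g\) is confined to a compact set, then \(d(y',y)\) is bounded, and hence so are all \(h_j(y',y)\). Then \(\gamma(y',y)\) is confined to a compact, hence finite, subset of \(\Gamma\). Thus \(\Lambda_Y\) is locally finite, and \(Y\) is a cocompact FLC cross section.\qed

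\section{Groups of bounded complexity}

We first show that a controlled lift can be built from finitely many data.

\begin{lem}\label{lem:local}
Let \(E\) be a vector extension of a simply connected Lie group \(G\). Let \(P\subset G\) be an FLC Delone set, \(O\) a connected, open, relatively compact set with \(OP=G\), and \(S\coloneqq PP^{-1}\cap O^{-1}O\). Suppose that \(\sigma_o:S\to E\) satisfies \(q\circ\sigma_o=\mathrm{id}_S\), and \(\sigma_o(ss')=\sigma_o(s)\sigma_o(s')\) whenever \(s,s',ss'\in S\). Then \(P\) has a controlled lift.
\end{lem}

\begin{proof}
The constants \(\sigma_o(pp'^{-1})\) on the overlaps \(Op\cap Op'\) are the transition functions of a principal bundle over \(G\), whose structure group is \(E\) with the discrete topology. This bundle is a covering space of \(G\), hence trivial. As the tiles \(Op\) are connected, there is \(\sigma:P\to E\) with \(\sigma(p)\sigma(p')^{-1}=\sigma_o(pp'^{-1})\) whenever \(Op\) and \(Op'\) overlap. The element \(p^{-1}q(\sigma(p))\) is the same for overlapping tiles, so it does not depend on \(p\). Multiplying \(\sigma\) on the right by a constant, we get \(q\circ\sigma=\mathrm{id}_P\).

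Given a compact set \(C\), choose a compact connected set \(C'\supseteq O\cup OC\) and put \(l\coloneqq|PP^{-1}\cap O^{-1}C'|\). If \(pp'^{-1}\in C\), then the connected set \(C'p'\) contains \(Op\) and \(Op'\) and meets at most \(l\) tiles. So these two tiles are joined by a chain of at most \(l\) overlapping tiles, and \(\sigma(p)\sigma(p')^{-1}\) is a product of at most \(l\) elements of \(\sigma_o(S)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:fin}]
It suffices to treat the groups with \(\cx(G)=m\). For an alternating bilinear product \(c\) on \(\R^n\), let \(\ast_c\) be the Baker--Campbell--Hausdorff series truncated after degree \(n\). To each \(\mathcal{T}\subseteq\{1,\dotsc,m\}^3\) we attach a system of polynomial equations over \(\Q\) in the unknowns \(c\) and \(x_1,\dotsc,x_m\in\R^n\). It consists of the Jacobi identity, the vanishing of all brackets of length \(n+1\), and
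\[x_i\ast_cx_j=x_l\quad\text{for all }(i,j,l)\in\mathcal{T}.\]
Let \(\R[\epsilon]\), with \(\epsilon^2=0\), be the ring of dual numbers. Call a real solution \((c,(x_i))\) {\bf rigid} if for every solution \((c+\epsilon\dot c,(x_i+\epsilon\dot x_i))\) of the same system over \(\R[\epsilon]\), there is \(A\in\gl_n(\R)\) with \(\dot c=A\cdot c\). Let \(\mathcal{B}\) be the set of brackets \(c\) that occur in a rigid solution for some \(\mathcal{T}\). By the Tarski--Seidenberg principle, \(\mathcal{B}\) is semialgebraic.

We claim that \(\mathcal{B}\) meets only finitely many isomorphism classes. For a derivation \(\delta\), the map \(t\mapsto t+\epsilon\delta(t)\) is a ring homomorphism, so it sends solutions to solutions. Hence for \(c\in\mathcal{B}\) we have \(\delta c=A\cdot c\) for some \(A\). By \eqref{eq:conn} and Lemma~\ref{lem:descent}, \((\R^n,c)\) is defined over \(\Ralg\). So \(\mathcal{B}\) meets only countably many classes. Isomorphism is a semialgebraic equivalence relation on \(\mathcal{B}\), and therefore has a semialgebraic set of representatives~\cite[Ch.~6, (1.2)]{vdD}. A countable semialgebraic set is finite, which proves the claim.

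Now let \(G=(\R^n,\ast_c)\) be a nilpotent group with \(\cx(G)=m\), attained by \(P\) and \(O\). Write \(S=PP^{-1}\cap O^{-1}O=\{x_1,\dotsc,x_m\}\), and let \(\mathcal{T}\) record all relations \(x_i\ast_cx_j=x_l\) that hold in \(S\). We show that this solution is rigid, so that \(c\in\mathcal{B}\). Given a solution over \(\R[\epsilon]\) as above, regard \(\fe\coloneqq(\R[\epsilon]^n,c+\epsilon\dot c)\) as a real nilpotent Lie algebra. Its group \(E\) is a vector extension of \(G\) with kernel \(\epsilon\R^n\), and \(\sigma_o(x_i)\coloneqq x_i+\epsilon\dot x_i\) satisfies the hypothesis of Lemma~\ref{lem:local}. By Proposition~\ref{prop:average}, some map \(x\mapsto x+\epsilon Ax\) is a Lie algebra homomorphism \(\fg\to\fe\). Comparing the coefficients of \(\epsilon\) gives
\[\dot c(x,y)+c(Ax,y)+c(x,Ay)=Ac(x,y),\]
that is, \(\dot c=A\cdot c\).
\end{proof}

\end{document}
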